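\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,shuffle}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{thm}[df]{Theorem}
\newtheorem{qu}[df]{Question}
\newtheorem{mt}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[df]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathfrak{F}_2}
\newcommand{\QY}{\Q\langle Y\rangle}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dmr}{\mathfrak{dmr}}
\newcommand{\addmr}{\mathfrak{addmr}}
\newcommand{\dsA}{\mathfrak{ds}_{\mathcal A}}
\newcommand{\DMR}{\mathrm{DMR}}
\newcommand{\AdDMR}{\mathrm{AdDMR}}
\newcommand{\DSA}{\mathrm{DS}_{\mathcal A}}
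\newcommand{\Zf}{\mathcal Z^{f}}
\newcommand{\ZAf}{\mathcal Z^{f}_{\mathcal A}}
\newcommand{\cS}{\mathcal S}
\newcommand{\tD}{\widetilde\Delta_*}
\newcommand{\pair}[2]{\langle #1\mid #2\rangle}

\title[Adjoint double shuffle relations]{On adjoint double shuffle relations and the formal Kaneko--Zagier conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer the refined form of Jarossay's question affirmatively: the adjoint double shuffle relations are equivalent to the extended double shuffle relations. Neither the adjoint reduction relations nor reduction modulo $\pi^2$ is needed. The proof goes through the formal Kaneko--Zagier conjecture, which we also establish. Finally, we identify Jarossay's original, unrefined scheme with the arc space of the double shuffle group.
\end{abstract}

\tableofcontents

\section{Introduction}

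Comparing the series and the integral expressions of multiple zeta values gives the \emph{extended double shuffle relations} \cite{IKZ,Racinet}, which conjecturally generate all relations among these numbers. Their solutions with $\zeta(2)=-\lambda^2/24$ form a torsor $\DMR_\lambda$ under Racinet's group $\DMR_0$. The universal algebra in which they hold is the algebra $\Zf$ of formal multiple zeta values.

Finite and symmetric multiple zeta values obey a different system, consisting of the harmonic relations and the \emph{linear shuffle relations} \cite{KZ,Jarossay14}. Let $\ZAf$ be the universal algebra for this system. If $\phi$ is the generating series of multiple zeta values modulo $\pi^2$, then the symmetric values are among the coefficients of $\phi^{-1}x_1\phi$. The full set of coefficients satisfies Jarossay's \emph{adjoint double shuffle relations} \cite{Jarossay}.

Jarossay asked whether $\Ad(x_1)\colon\phi\mapsto\phi^{-1}x_1\phi$ maps $\DMR_0$ onto the scheme of solutions of these relations, which we denote by $\AdDMR_0^{\mathrm J}$. Anzawa \cite{Anzawa1} found a counterexample. He refined the question by passing to the subscheme $\AdDMR_0$ of solutions conjugate to $x_1$, and then proved the following.

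\begin{thm}[{\cite[Main Theorem~1]{Anzawa2}}]\label{thm:Anzawa}
The map $\Ad(x_1)$ identifies $\DMR_0$ with the intersection of $\AdDMR_0$ and the group defined by the adjoint reduction relations.
\end{thm}

We remove the reduction relations from this statement, and we allow any value of $\lambda$ (see Definition~\ref{df:sets}).

\begin{mt}\label{mt:1}
For every commutative $\Q$-algebra $R$ and every $\lambda\in R$, we have
\[
\DMR_\lambda(R)\cong\AdDMR_\lambda(R).
\]
\end{mt}

We derive this from a result that assumes only the relations among symmetric values.

\begin{mt}\label{mt:2}
Sending formal finite multiple zeta values to formal symmetric multiple zeta values gives an isomorphism
\[
\ZAf\cong\Zf/\zeta^f(2)\Zf.
\]
\end{mt}

This is the \emph{formal Kaneko--Zagier conjecture} \cite[\S3]{BR}. Surjectivity is the formal version of Yasuda's theorem \cite{Yasuda}. Bachmann and Risan \cite{BR} proved injectivity in even weight and depth at most four.

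Main Theorem~\ref{mt:2} also lets us describe all counterexamples to the original question.

\begin{mt}\label{mt:3}
For every commutative $\Q$-algebra $R$, we have
\[
\DMR_0(R[[t]])\cong\AdDMR_0^{\mathrm J}(R).
\]
\end{mt}

The main new observation is that the linear shuffle relations depend linearly on a linear form on $\Q x_0\oplus\Q x_1$. The harmonic antipode produces them for a second form. They then hold for all forms, and their solution space becomes a representation of $\mathfrak{sl}_2$. From this we construct a Lie element satisfying the reduction relations. To show that it lies in the double shuffle Lie algebra, we strengthen the coproduct computation of \cite[\S6]{Anzawa2}.

All results concern formal relations. We do not prove the Kaneko--Zagier conjecture for the actual numbers, and we do not treat the cyclotomic version of Jarossay's question.

\section{Preliminaries}

\subsection*{The shuffle coproduct}

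Put $X=\{x_0,x_1\}$, $V=\Q x_0\oplus\Q x_1$ and $U=\Q\langle X\rangle$. The \emph{weight} of a word is its length, and its \emph{depth} is its degree in $x_1$. The pairing $\pair{\cdot}{\cdot}$ makes the words orthonormal. Let $\Delta_\shuffle$ be the coproduct for which $x_0,x_1$ are primitive, $S_X$ its antipode, and $\shuffle$ its transpose. The primitive elements form the free Lie algebra $\F$ \cite{Reutenauer}.

For a linear form $\gamma\in V^\vee$, define $\ell_\gamma,r_\gamma\colon U\to U$ and $\partial_\gamma\colon U\to U\otimes U$ as follows. They vanish on $1$, and for $v_1,\dots,v_n\in V$,
\begin{gather*}
\ell_\gamma(v_1\cdots v_n)=\gamma(v_1)v_2\cdots v_n,\qquad
r_\gamma(v_1\cdots v_n)=\gamma(v_n)v_1\cdots v_{n-1},\\
\partial_\gamma(v_1\cdots v_n)=\sum_i\gamma(v_i)\,v_1\cdots v_{i-1}\otimes v_{i+1}\cdots v_n .
\end{gather*}
Put $\nabla_\gamma=r_\gamma-\ell_\gamma$. For $x\in V$ and $f\in U$ without constant term,
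\begin{equation}\label{eq:lr}
\ell_\gamma r_\gamma[x,f]=\gamma(x)\nabla_\gamma f .
\end{equation}
We use the basis $\alpha,\beta$ of $V^\vee$ given by
\[
\alpha(x_0)=0,\quad\alpha(x_1)=1,\qquad\beta(x_0)=\beta(x_1)=1 .
\]
The group $\GL(V)$ acts on $U$ by Hopf algebra automorphisms. The involution $\tau\colon x_0\mapsto x_1-x_0$, $x_1\mapsto x_1$ satisfies $\alpha\circ\tau=\beta$.

For $f\in U$ with $\Delta_\shuffle f=\sum f'\otimes f''$, put $\theta(f)=\sum S_X(f')x_1f''$. Then $\theta(1)=x_1$ and $\theta(fx)=[\theta(f),x]$ for $x\in V$, so $\theta$ takes values in $\F$. The next lemma collects known facts (compare \cite[\S2]{Schneps}).

\begin{lem}\label{lem:Lie}
Let $\Psi\in\F$.
\begin{enumerate}
\item We have $\partial_\gamma\Psi=(S_X\otimes\id)\Delta_\shuffle(\ell_\gamma\Psi)$.
\item If $\Psi$ has no linear term and none of its words begins with $x_0$, then $\Psi=0$.
\item If $\Psi$ has no linear term and $\ell_\alpha r_\alpha\Psi=0$, then $\Psi\in[x_0,\F]$.
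\end{enumerate}
\end{lem}

\begin{proof}
(1). This is clear for $\Psi\in V$. For $x\in V$, we have $\ell_\gamma[\Psi,x]=(\ell_\gamma\Psi)x-\gamma(x)\Psi$. Hence replacing $\Psi$ by $[\Psi,x]$ changes either side $Z$ of the identity into
\[
Z(1\otimes x)-(x\otimes1)Z+\gamma(x)(\Psi\otimes1-1\otimes\Psi).
\]
The claim follows by induction on the weight.

(2). By (1) with $\gamma=\beta-\alpha$, the letter $x_0$ does not occur in $\Psi$. So $\Psi\in\F\cap\Q[x_1]=\Q x_1$, and $\Psi=0$.

(3). We may assume that $\Psi$ is homogeneous of depth $d\ge1$. Inserting $x_1$ between the tensor factors in (1) gives $d\Psi=\theta(\ell_\alpha\Psi)$. By hypothesis $\ell_\alpha\Psi=fx_0$ for some $f$, and so $d\Psi=[\theta(f),x_0]$.
\end{proof}

\subsection*{The harmonic coproduct}

Put $y_n=x_0^{n-1}x_1$ for $n\ge1$, $Y=\{y_1,y_2,\dots\}$ and $y_0=1$. We regard $\QY$ as the subalgebra $\Q\oplus Ux_1$ of $U$, and $\pi_Y\colon U\to\QY$ is the projection along $Ux_0$. The harmonic coproduct is the algebra homomorphism given by $\Delta_*(y_n)=\sum_{i+j=n}y_i\otimes y_j$. Its transpose is $*$ and its antipode is $S_*$. Put $\tD f=\Delta_*f-f\otimes1-1\otimes f$.

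From now on, \emph{primitive} and \emph{group-like} refer to $\Delta_*$, and a group-like series has constant term $1$. All maps are extended to the weight completions over a commutative $\Q$-algebra $R$.

Let $\iota$ be the anti-automorphism of $\QY$ with $\iota(y_n)=(-1)^ny_n$. It is compatible with $\Delta_*$, and
\begin{equation}\label{eq:iota}
\iota(fx_1)=-S_X(f)x_1,\qquad x_1\iota(u)=S_X(u)x_1\qquad(f\in U,\ u\in\QY).
\end{equation}
Let $D$ be the derivation of $U$ with $Dx_0=1$ and $Dx_1=0$. It kills every Lie element without linear term, and $Dy_n=(n-1)y_{n-1}$ for $n\ge1$. Derivations act on $\QY^{\otimes2}$ by the Leibniz rule. A check on generators gives $\Delta_*D=D\Delta_*$.

\begin{lem}\label{lem:harm}
\begin{enumerate}
\item If $F=\sum_{n\ge0}y_{n+1}A_n=\sum_{n\ge0}B_ny_{n+1}$ with $A_n,B_n\in\QY$ and $DF=0$, then $DA_n=-(n+1)A_{n+1}$ and $DB_n=-(n+1)B_{n+1}$.
\item We have $S_*=\tau\circ\iota$.
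\item If $P$ is primitive and $w\ge1$, then $w\pair{P}{y_1^w}=(-1)^{w-1}\pair{P}{y_w}$.
\item The centralizer of $\Delta_*y_1$ in $\QY^{\otimes2}$ is $\Q[y_1]^{\otimes2}$.
\end{enumerate}
\end{lem}

Part (2) appears in \cite[\S2]{Ren}, and part (4) in \cite[\S6]{Anzawa2}.

\begin{proof}
(1). Collect the terms of $DF$ according to their first, respectively last, letter in $Y$.

(2). Put $z=x_0-x_1$. Both maps are anti-homomorphisms, and $\tau\iota(y_n)=-z^{n-1}x_1$. The telescoping identity $x_0^{n-1}-z^{n-1}=\sum_{i=1}^{n-1}z^{i-1}x_1x_0^{n-1-i}$ gives $\sum_{i+j=n}\tau\iota(y_i)y_j=0$ for $n\ge1$. These equations characterize $S_*(y_n)$.

(3). Pair $P$ with Newton's identity $\sum_{j=1}^{w-1}(-1)^{j-1}y_j*y_1^{w-j}=wy_1^w+(-1)^wy_w$.

(4). The space $\QY$ is the direct sum of $\Q[y_1]$ and the spaces $\Q[y_1]\,m\,\Q[y_1]$, where $m$ runs over the nonempty words in $Y$ that neither begin nor end with $y_1$. The tensor product of two summands is a free module of rank one over a polynomial ring, whose variables are multiplications by $y_1$. On it, $\ad(\Delta_*y_1)$ acts as a linear form in these variables. This form is nonzero except on $\Q[y_1]^{\otimes2}$.
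\end{proof}

\section{Double shuffle Lie algebra and group}

\begin{df}[\cite{Racinet}]
The space $\dmr_0$ consists of the $\psi\in\F$ without terms of weight $\le2$ for which
\[
\psi_*=\pi_Y(\psi)+\sum_{n\ge2}\frac{(-1)^{n-1}}n\pair{\psi}{y_n}y_1^n
\]
is primitive. For $\lambda\in R$, the set $\DMR_\lambda(R)$ consists of the exponentials $\phi$ of Lie series over $R$ without linear term such that $\pair{\phi}{y_2}=-\lambda^2/24$ and
\[
\phi_*=\Gamma_\phi(y_1)\pi_Y(\phi),\qquad
\Gamma_\phi(s)=\exp\Bigl(\sum_{n\ge2}\frac{(-1)^{n-1}}n\pair{\phi}{y_n}s^n\Bigr),
\]
is group-like.
\end{df}

Without the condition on $\pair{\phi}{y_2}$, these equations define the affine scheme with coordinate ring $\Zf$ \cite{IKZ,Racinet}. Thus $\Zf/\zeta^f(2)\Zf$ represents $\DMR_0$.

The Ihara product is $\phi_1\circledast\phi_2=\phi_1\cdot\phi_2(x_0,\phi_1^{-1}x_1\phi_1)$. Its exponential is $\exp^\circledast(\psi)=\sum_ns_\psi^n(1)/n!$. Here $s_\psi$ is the sum of left multiplication by $\psi$ and the derivation $x_0\mapsto0$, $x_1\mapsto[x_1,\psi]$.

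\begin{thm}[{\cite[Theorem~I]{Racinet}}]\label{thm:Racinet}
The set $\DMR_0(R)$ is a group under $\circledast$, and $\exp^\circledast$ maps the completion of $R\otimes\dmr_0$ bijectively onto it. For every $\lambda\in R$, the set $\DMR_\lambda(R)$ is nonempty, and the left action of $\DMR_0(R)$ on it is free and transitive.
\end{thm}

We also use that Euler's formula for $\zeta(2n)$ follows from the extended double shuffle relations (see \cite[Proposition~2.1]{BR}). In generating series, it says that every $\phi\in\DMR_\lambda(R)$ satisfies
\begin{equation}\label{eq:Euler}
\Gamma_\phi(s)\Gamma_\phi(-s)=e^{-\lambda s/2}\,\frac{E_\lambda(s)}s,
\qquad E_\lambda(s):=\sum_{n\ge1}\frac{\lambda^{n-1}s^n}{n!}.
\end{equation}

\section{Adjoint double shuffle spaces and sets}

\subsection*{The linear shuffle relations}

Let $T$ be a central variable of weight $1$, and extend $\Delta_*$ linearly over $T$. Define $f\mapsto f_\#$ by $(x_0^nx_1u)_\#=T^nu$ for words $u$ in $Y$, and by sending all other words in $X$ to $0$. Put $f_\cS=f_\#|_{T=0}$. Then
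\begin{equation}\label{eq:sharp}
[x_0,f]_\#=Tf_\#,\qquad[x_1,\psi]_\cS=(\nabla_\alpha\psi)x_1\qquad(f\in U,\ \psi\in\F).
\end{equation}

A series $G$ in $Y$ satisfies the \emph{linear shuffle relations} if
\begin{equation}\label{eq:LS}
\pair{G}{u\shuffle v}=\pair{G}{\iota(u)v}\qquad(u,v\in\QY).
\end{equation}
For a Lie series $\Psi$, Lemma~\ref{lem:Lie}(1) gives $\pair{\Psi}{S_X(u)x_1v}=\pair{\Psi}{x_1(u\shuffle v)}$. By \eqref{eq:iota}, this means that $\Psi_\cS$ satisfies \eqref{eq:LS}.

\subsection*{The sets and their linearizations}

\begin{df}\label{df:sets}
\begin{enumerate}
\item The set $\AdDMR_\lambda(R)$ consists of the series $\Phi=\phi^{-1}x_1\phi$, with $\phi$ the exponential of a Lie series over $R$, for which $E_\lambda(\Phi)_\#$ is group-like.
\item The set $\DSA(R)$ consists of the group-like series in $R\langle\langle Y\rangle\rangle$ satisfying \eqref{eq:LS}.
\item The set $\AdDMR_0^{\mathrm J}(R)$ consists of the Lie series $\Phi$ over $R$ with linear term $x_1$ for which $\Phi_\#$ is group-like.
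\end{enumerate}
\end{df}

Note that $E_0(\Phi)=\Phi$. The use of $e^{\lambda\Phi}$ for general $\lambda$ follows \cite{Jarossay,Hirose}. By definition, $\ZAf$ represents $\DSA$.

\begin{df}
The space $\dsA$ consists of the primitive elements of $\QY$ satisfying \eqref{eq:LS}. The space $\addmr_0^{\mathrm J}$ consists of the $\Psi\in\F$ without linear term for which $\Psi_\#$ is primitive. We put $\addmr_0=\addmr_0^{\mathrm J}\cap[x_1,\F]$.
\end{df}

\begin{rmk}
The definitions in \cite{Anzawa2} also require the terms of weights $2$ and $3$ to vanish. Since $\dmr_0$ begins in weight $3$, our results show that this is automatic for $\lambda=0$.
\end{rmk}

The next statement is due to Jarossay \cite[\S3]{Jarossay}. We include the short proof.

\begin{prop}\label{prop:welldef}
If $\phi\in\DMR_\lambda(R)$, then
\begin{equation}\label{eq:factor}
E_\lambda(\phi^{-1}x_1\phi)_\#=e^{-TD}(\iota\phi_*)\cdot e^{\lambda y_1/2}\cdot\phi_* ,
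\end{equation}
and $\phi^{-1}x_1\phi\in\AdDMR_\lambda(R)$. If $\psi\in\dmr_0$, then $[x_1,\psi]\in\addmr_0$.
\end{prop}

\begin{proof}
Write $\phi^{-1}x_1=\sum y_{n+1}A_n$. Since $\phi^{-1}=S_X\phi$, \eqref{eq:iota} gives $A_0=\iota\pi_Y(\phi)$. As $D\phi^{-1}=0$, Lemma~\ref{lem:harm}(1) gives $(\phi^{-1}x_1)_\#=e^{-TD}A_0$. Therefore
\[
\bigl(\phi^{-1}E_\lambda(x_1)\phi\bigr)_\#=e^{-TD}(\iota\pi_Y\phi)\cdot\frac{E_\lambda(y_1)}{y_1}\cdot\pi_Y\phi .
\]
Substituting $\pi_Y\phi=\Gamma_\phi(y_1)^{-1}\phi_*$ and using \eqref{eq:Euler}, we obtain \eqref{eq:factor}. Each of its three factors is group-like. For the last assertion, take $\lambda=0$ and $\phi=1+\varepsilon\psi$ over $\Q[\varepsilon]/(\varepsilon^2)$.
\end{proof}

\section{The refined Jarossay question and the main theorems}

\subsection*{The refined question}

The map $\Ad(x_1)$ carries $\circledast$ to the product $\Phi_1\circledast_1\Phi_2=\Phi_2(x_0,\Phi_1)$. Likewise, $\ad(x_1)$ carries the Ihara bracket to the bracket associated with $\circledast_1$ \cite[\S4]{Anzawa2}. The questions of \cite{Anzawa1} and \cite[\S5]{Anzawa2} thus reduce to the following.

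\begin{qu}\label{qu}
Are $\Ad(x_1)\colon\DMR_0(R)\to\AdDMR_0(R)$ and $\ad(x_1)\colon\dmr_0\to\addmr_0$ bijective?
\end{qu}

\subsection*{Related results}

By \eqref{eq:lr}, the adjoint reduction relations for $[x_1,\psi]$ read
\begin{equation}\label{eq:red}
\nabla_\beta\psi=0 .
\end{equation}
Theorem~\ref{thm:Anzawa} answers Question~\ref{qu} under this assumption. Condition \eqref{eq:red} is the speciality condition of Kashiwara--Vergne theory \cite[Theorem~2.1]{Schneps}. Enriquez--Furusho, Schneps and Kawamura proved independently that it holds on $\dmr_0$; see \cite{EF} and its introduction. Other proofs are given in \cite{Ren,Anzawa2}.

\subsection*{Main Theorems}

\begin{thm}\label{thm:main}
For every commutative $\Q$-algebra $R$ and every $\lambda\in R$, the following maps are bijective.
\begin{enumerate}
\item $\DMR_\lambda(R)\to\AdDMR_\lambda(R)$, $\ \phi\mapsto\phi^{-1}x_1\phi$.
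\item $\DMR_0(R)\to\DSA(R)$, $\ \phi\mapsto(\phi^{-1}x_1\phi)_\cS$.
\item $\DMR_0(R[[t]])\to\AdDMR_0^{\mathrm J}(R)$, $\ \phi\mapsto\sum_n\ad(x_0)^n\Phi_n$, where $\phi^{-1}x_1\phi=\sum_nt^n\Phi_n$.
\end{enumerate}
\end{thm}

The maps are well defined by Proposition~\ref{prop:welldef}. For (3), note that \eqref{eq:sharp} gives
\[
\Bigl(\sum_n\ad(x_0)^n\Phi_n\Bigr)_\#=(\phi^{-1}x_1\phi)_\#\big|_{t=T}.
\]
Parts (1) and (3) are Main Theorems~\ref{mt:1} and~\ref{mt:3}. By \eqref{eq:factor}, the coefficient of $y_{k_1}\cdots y_{k_r}$ in $(\phi^{-1}x_1\phi)_\cS$ is
\[
\sum_{j=0}^r(-1)^{k_1+\dots+k_j}\pair{\phi_*}{y_{k_j}\cdots y_{k_1}}\pair{\phi_*}{y_{k_{j+1}}\cdots y_{k_r}}.
\]
For the universal $\phi$, this is the formal symmetric multiple zeta value. So part (2) and Yoneda's lemma give Main Theorem~\ref{mt:2}.

\begin{cor}
Let $\mathcal Z$ be the $\Q$-algebra of real multiple zeta values. The following are equivalent.
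\begin{enumerate}
\item The extended double shuffle relations generate all relations in $\mathcal Z$.
\item The harmonic and linear shuffle relations generate all relations among symmetric multiple zeta values in $\mathcal Z/\zeta(2)\mathcal Z$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $I$ be the kernel of $\Zf\twoheadrightarrow\mathcal Z$. By Main Theorem~\ref{mt:2}, (2) says that $I\subset\zeta^f(2)\Zf$. Since $\zeta(2)\ne0$, this implies $I=\zeta^f(2)I$. Then $I\subset\bigcap_n\zeta^f(2)^n\Zf$, which is $0$ because $\Zf$ is graded. The converse is clear.
\end{proof}

\section{A proof of Theorem~\ref{thm:main}}

The theorem will follow from its linear counterpart.

\begin{prop}\label{prop:linear}
The following linear maps are bijective.
\begin{enumerate}
\item $\dmr_0\to\addmr_0$, $\ \psi\mapsto[x_1,\psi]$.
\item $\dmr_0\to\dsA$, $\ \psi\mapsto[x_1,\psi]_\cS$.
\item $\Q[t]\otimes\dmr_0\to\addmr_0^{\mathrm J}$, $\ t^n\otimes\psi\mapsto\ad(x_0)^n[x_1,\psi]$.
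\end{enumerate}
\end{prop}

These maps are well defined by Proposition~\ref{prop:welldef} and \eqref{eq:sharp}, and all the spaces are graded. We prove (2), then (3), then (1). In the next two subsections, $w\ge2$ is fixed and $L$ is the weight $w$ part of $\F$.

\subsection*{Varying the linear form}

For $\gamma\in V^\vee$, define $\Lambda_\gamma\colon U\to U\otimes U$ by
\[
\Lambda_\gamma=\partial_\gamma+(S_X\otimes\id)\circ(r_\gamma\otimes\id+\id\otimes r_\gamma)\circ\Delta_\shuffle .
\]
Let $\mathcal L_\gamma$ be the space of $k\in U$ of weight $w-1$ with $S_Xk=-k$ and $\Lambda_\gamma k=0$. The next lemma is closely related to the cut operator of Kaneko and Zagier (see \cite[\S3]{BR}).

\begin{lem}\label{lem:LS}
For $k\in U$ of weight $w-1$, the following are equivalent:
\[
\text{(a) $kx_1$ satisfies \eqref{eq:LS};}\qquad
\text{(b) $k\in\mathcal L_\alpha$;}\qquad
\text{(c) $k\in\nabla_\alpha L$.}
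\]
\end{lem}

\begin{proof}
Put $K=kx_1$. For $u=1$, relation \eqref{eq:LS} is empty. For $v=1$, it says $\iota K=K$, that is, $S_Xk=-k$. For $u=u'x_1$ and $v=v'x_1$, we have
\begin{align*}
\pair{K}{u\shuffle v-\iota(u)v}
&=\pair{k}{u'x_1\shuffle v'+u'\shuffle v'x_1}+\pair{k}{S_X(u')x_1v'}\\
&=\pair{\Lambda_\alpha k}{S_X(u')\otimes v'} .
\end{align*}
Thus (a) and (b) are equivalent. By \eqref{eq:sharp}, (c) implies (a).

Assume (a). The relations \eqref{eq:LS} are homogeneous for the depth, so we may assume that $K$ has depth $d$. Let $m$ be a word in $Y$ of depth $d$. The factorizations $x_1m=px_1v$ correspond to the $d+1$ factorizations $m=m_1v$ into words in $Y$, and $S_X(p)=\iota(m_1)$ by \eqref{eq:iota}. Hence
\[
\pair{\theta(K)}{x_1m}=\sum_{m=m_1v}\pair{K}{\iota(m_1)\shuffle v}=(d+1)\pair{K}{m}.
\]
So $\theta(K)_\cS=(d+1)K$. Since $\theta(K)=-[x_1,\theta(k)]$, we get $(d+1)k=-\nabla_\alpha\theta(k)$, which proves (c).
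\end{proof}

\begin{lem}\label{lem:N}
The space $\mathcal N=\mathcal L_\alpha\cap\mathcal L_\beta$ is stable under $\GL(V)$. If $kx_1\in\dsA$ has weight $w$, then $k\in\mathcal N$.
\end{lem}

\begin{proof}
The map $\Lambda_\gamma$ is linear in $\gamma$, so $\mathcal N=\bigcap_{\gamma\in V^\vee}\mathcal L_\gamma$. Every $g\in\GL(V)$ commutes with $S_X$ and satisfies
\[
\Lambda_\gamma\circ g=(g\otimes g)\circ\Lambda_{\gamma\circ g}.
\]
This gives the first assertion.

If $K=kx_1\in\dsA$, then $k\in\mathcal L_\alpha$, $\iota K=K$ and $S_*K=-K$. Lemma~\ref{lem:harm}(2) gives $\tau k=-k$. Hence $(\tau\otimes\tau)\Lambda_\beta k=\Lambda_\alpha\tau k=0$.
\end{proof}

Put $P_\gamma=L\cap\ker\nabla_\gamma$.

\begin{lem}\label{lem:W}
The space $W=P_\alpha+P_\beta$ is stable under $\GL(V)$.
\end{lem}

\begin{proof}
Let $\mathfrak h$ be the kernel of the bracket $V\otimes L\to\F$. It is stable under $\GL(V)$. For $\gamma\in V^\vee$, let $\mathfrak h_\gamma\subset L$ be its image under $\gamma\otimes\id$. Applying $\ell_\gamma r_\gamma$ to the bracket and using \eqref{eq:lr}, we get $\mathfrak h_\gamma\subset P_\gamma$.

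Let $\psi\in P_\alpha$. By \eqref{eq:lr} and Lemma~\ref{lem:Lie}(3), $[x_1,\psi]=[x_0,\psi']$ for some $\psi'\in L$. Then $x_1\otimes\psi-x_0\otimes\psi'\in\mathfrak h$, so $\psi\in\mathfrak h_\alpha$. Thus $P_\alpha=\mathfrak h_\alpha$, and applying $\tau$ gives $P_\beta=\mathfrak h_\beta$. Hence $W$ is the image of the equivariant contraction $V^\vee\otimes\mathfrak h\to L$.
\end{proof}

\begin{prop}\label{prop:special}
For every $k\in\mathcal N$, there is $\psi\in L$ with $\nabla_\alpha\psi=k$ and $\nabla_\beta\psi=0$.
\end{prop}

\begin{proof}
Consider the $\mathfrak{sl}_2$-triple of derivations of $U$ given by
\[
\mathbf e\colon(x_0,x_1)\mapsto(0,x_0),\qquad
\mathbf h\colon(x_0,x_1)\mapsto(x_0,-x_1),\qquad
\mathbf f\colon(x_0,x_1)\mapsto(x_1,0).
\]
By Lemmas~\ref{lem:N} and~\ref{lem:W}, $\mathcal N$ and $W$ are finite-dimensional $\mathfrak{sl}_2$-modules. The map $\nabla_\alpha$ commutes with $\mathbf e$, because $\alpha\circ\mathbf e=0$ on $V$. It raises the eigenvalue of $\mathbf h$ by one, because it deletes a letter $x_1$.

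We have to prove that $\mathcal N\subset\nabla_\alpha P_\beta$. The space $\nabla_\alpha P_\beta=\nabla_\alpha W$ is stable under $\mathbf e$. It therefore suffices to treat $k\in\mathcal N$ with $\mathbf fk=0$ and $\mathbf hk=-mk$, where $m\ge0$. Such a vector satisfies $\mathbf e^{m+1}k=0$.

By Lemma~\ref{lem:LS}, $k=\nabla_\alpha\psi$ for some $\psi\in L$. Passing to a component, we may assume that $\mathbf h\psi=-(m+1)\psi$. Now $\nabla_\alpha\mathbf e^{m+1}\psi=\mathbf e^{m+1}k=0$, so
\[
\mathbf e^{m+1}\psi\in P_\alpha\subset W .
\]
In any finite-dimensional $\mathfrak{sl}_2$-module, $\mathbf e^{m+1}$ is injective on the eigenspace of $\mathbf h$ with eigenvalue $-(m+1)$. Applying this to $L/W$ gives $\psi\in W$. Hence $k\in\nabla_\alpha W$.
\end{proof}

\subsection*{Auxiliary series}

The series in this subsection, and the idea of applying $\Delta_*$ to a commutator identity among them, come from \cite[\S6]{Anzawa2}. There the whole of $[x_1,\psi]_\#$ is assumed to be primitive. We assume this only at $T=0$.

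For $\psi\in L$, write
\[
\psi x_1=\sum_{n\ge0}y_{n+1}A_n=\sum_{n\ge0}B_ny_{n+1},\qquad A_{-1}=B_{-1}=0 .
\]
Then $A_0=(\ell_\alpha\psi)x_1$ and $B_0=(r_\alpha\psi)x_1=\pi_Y\psi$. Also $A_n=B_n=0$ for $n\ge w$, since $\pair{\psi}{x_0^w}=0$. Lemma~\ref{lem:harm}(1) gives
\begin{equation}\label{eq:AB}
A_n=\frac{(-D)^n}{n!}A_0,\qquad B_n=\frac{(-D)^n}{n!}B_0,\qquad[x_1,\psi]_\#=B_0-e^{-TD}A_0 .
\end{equation}
For $n\ge-1$, put
\[
C_n=\sum_{i\ge0}(B_{n+i}y_i-y_iA_{n+i}).
\]
Then $C_{-1}=0$ and $C_0=(\nabla_\beta\psi)x_1$. For $n\ge0$, we have
\[
D\sum_{i\ge0}B_{n+i}y_i=\sum_{i\ge0}\bigl(-(n+i+1)+i\bigr)B_{n+1+i}y_i ,
\]
and likewise for the terms in $A$. Thus
\begin{equation}\label{eq:DC}
DC_n=-(n+1)C_{n+1}\qquad(n\ge0).
\end{equation}

\begin{prop}\label{prop:criterion}
Let $\psi\in L$, and assume that $K=[x_1,\psi]_\cS$ is primitive. Then $\psi\in\dmr_0$ if and only if $\nabla_\beta\psi=0$.
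\end{prop}

\begin{proof}
We have $K=B_0-A_0$ and $\pair{K}{y_1^w}=0$. Lemma~\ref{lem:harm}(3) then gives $\pair{K}{y_w}=0$. By \eqref{eq:AB}, each $B_n-A_n$ is primitive, so we may put
\[
\delta_n=\tD A_n=\tD B_n .
\]
Then $D\delta_n=-(n+1)\delta_{n+1}$ for $n\ge0$. We have
\[
\Delta_*(B_my_i)=\sum_{p+q=i}(B_my_p\otimes y_q+y_q\otimes B_my_p)+\delta_m\Delta_*y_i ,
\]
and there is a similar formula for $\Delta_*(y_iA_m)$. Summing them gives, for $n\ge-1$,
\begin{equation}\label{eq:master}
\Delta_*C_n=\sum_{q\ge0}(C_{n+q}\otimes y_q+y_q\otimes C_{n+q})+\sum_{i\ge1}[\delta_{n+i},\Delta_*y_i].
\end{equation}

Suppose that $\psi\in\dmr_0$. Then $\delta_0\in\Q[y_1]^{\otimes2}$, and hence $\delta_n=0$ for $n\ge1$. So \eqref{eq:master} with $n=-1$ becomes
\[
\sum_{q\ge1}(C_{q-1}\otimes y_q+y_q\otimes C_{q-1})=0 .
\]
The terms with second factor $y_1$ show that $C_0$ is a linear combination of letters of $Y$. Thus $C_0$ is a multiple of $y_w$. Since $\pair{C_0}{y_w}=\pair{K}{y_w}=0$, we get $C_0=0$, that is, $\nabla_\beta\psi=0$.

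Conversely, suppose that $C_0=0$. By \eqref{eq:DC}, all $C_n$ vanish, and \eqref{eq:master} reduces to
\begin{equation}\label{eq:delta}
\sum_{i\ge1}[\delta_{n+i},\Delta_*y_i]=0\qquad(n\ge-1).
\end{equation}
We claim that $\delta_n=0$ for $n\ge1$. Otherwise, let $m\ge1$ be maximal with $\delta_m\ne0$. Taking $n=m-1$ and $n=m-2$ gives
\[
[\delta_m,\Delta_*y_1]=0,\qquad[\delta_{m-1},\Delta_*y_1]+[\delta_m,\Delta_*y_2]=0 .
\]
By Lemma~\ref{lem:harm}(4), $\delta_m\in\Q[y_1]^{\otimes2}$. In particular, $\delta_m$ commutes with $y_1\otimes y_1$. Let $D'$ be the derivation of $\QY$ that sends $y_1$ to $y_2$ and kills the other letters. Applying $D'$ to the first equation gives
\[
[D'\delta_m,\Delta_*y_1]+[\delta_m,\Delta_*y_2]=0 .
\]
Comparing with the second equation and using Lemma~\ref{lem:harm}(4) again, we find $\delta_{m-1}-D'\delta_m\in\Q[y_1]^{\otimes2}$. On $\Q[y_1]^{\otimes2}$, the map $D$ vanishes and $DD'$ is multiplication by the weight. As $\delta_m$ has weight $w-m$,
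\[
-m\delta_m=D\delta_{m-1}=DD'\delta_m=(w-m)\delta_m .
\]
Thus $w\delta_m=0$, a contradiction. This proves the claim.

Now \eqref{eq:delta} with $n=-1$ shows that $\delta_0=p(y_1\otimes1,1\otimes y_1)$ for a homogeneous polynomial $p$ of degree $w$. The counit and coassociativity axioms give
\[
p(s_1,0)=0,\qquad p(s_1,s_2)+p(s_1+s_2,s_3)=p(s_2,s_3)+p(s_1,s_2+s_3).
\]
Differentiating in $s_3$ at $s_3=0$ and integrating in $s_2$, we obtain $p=c\,((s_1+s_2)^w-s_1^w-s_2^w)$ for some $c\in\Q$. Hence $\pi_Y\psi-cy_1^w$ is primitive. Since $\pair{\psi}{x_1^w}=0$, Lemma~\ref{lem:harm}(3) gives $-cw=(-1)^{w-1}\pair{\psi}{y_w}$. So this primitive element is $\psi_*$.

Finally, if $w=2$, then $0=\pair{K}{y_2}=2\pair{\psi}{x_0x_1}$, and $\psi=0$. In all cases $\psi\in\dmr_0$.
\end{proof}

\subsection*{The linear statements}

\begin{proof}[Proof of Proposition~\ref{prop:linear}(2)]
The space $\dsA$ vanishes in weights $0$ and $1$, since $1$ is not primitive and $\iota y_1=-y_1$. Let $kx_1\in\dsA$ have weight $w\ge2$. By Lemma~\ref{lem:N} and Proposition~\ref{prop:special}, there is $\psi\in L$ with $[x_1,\psi]_\cS=kx_1$ and $\nabla_\beta\psi=0$. Proposition~\ref{prop:criterion} gives $\psi\in\dmr_0$. This proves surjectivity.

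Injectivity is dual to Yasuda's theorem \cite{Yasuda}, and we prove it by an explicit formula. Let $\psi\in\dmr_0$ have weight $w$, and put $k=\nabla_\alpha\psi$. Propositions~\ref{prop:welldef} and~\ref{prop:criterion} give $\nabla_\beta\psi=0$. Let $\rho$ move the first letter of a word in $X$ to its end. Then
\[
\psi-\rho\psi=(\nabla_{\beta-\alpha}\psi)x_0+(\nabla_\alpha\psi)x_1=k(x_1-x_0).
\]
Since $\psi$ is a sum of commutators, $\sum_{j=0}^{w-1}\rho^j\psi=0$. Applying $\sum_{j=0}^{w-1}(j+1)\rho^j$ to the previous identity therefore gives
\[
\psi=\frac1w\sum_{j=0}^{w-1}(j+1)\,\rho^j\bigl(k(x_0-x_1)\bigr).
\]
So $k$ determines $\psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}(3)]
Suppose that $\sum_nt^n\otimes\psi_n$ lies in the kernel. Then $\sum_nT^n[x_1,\psi_n]_\#=0$. If $n$ were minimal with $\psi_n\ne0$, the coefficient of $T^n$ would give $[x_1,\psi_n]_\cS=0$, contrary to (2). So the map is injective.

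Let $\Psi\in\addmr_0^{\mathrm J}$ be homogeneous. Then $\Psi_\cS\in\dsA$, so (2) gives $\psi\in\dmr_0$ with $(\Psi-[x_1,\psi])_\cS=0$. This says that $\ell_\alpha r_\alpha(\Psi-[x_1,\psi])=0$. By Lemma~\ref{lem:Lie}(3),
\[
\Psi=[x_1,\psi]+[x_0,\Psi']
\]
for a homogeneous $\Psi'\in\F$ of smaller weight, and $\Psi'_\#$ is primitive by \eqref{eq:sharp}. If $\Psi'$ has weight $1$, then the constant $\Psi'_\#=\pair{\Psi'}{x_1}$ must vanish, so $[x_0,\Psi']=0$. Otherwise $\Psi'\in\addmr_0^{\mathrm J}$. Surjectivity follows by induction on the weight.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}(1)]
Injectivity follows from (2). Let $[x_1,\psi]\in\addmr_0$ be nonzero, with $\psi$ homogeneous. By (3),
\[
[x_1,\psi]=\sum_{n\ge0}\ad(x_0)^n[x_1,\psi_n],\qquad\psi_n\in\dmr_0 ,
\]
with homogeneous $\psi_n$. In particular, $\psi$ has weight at least $3$. Put $\chi_0=\psi_0-\psi$ and $\chi_n=\psi_n$ for $n\ge1$. Then
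\begin{equation}\label{eq:chi}
\sum_{n\ge0}T^n[x_1,\chi_n]_\#=0 .
\end{equation}
Setting $T=0$ gives $\nabla_\alpha\chi_0=0$. For $n\ge1$, Proposition~\ref{prop:criterion} gives $\nabla_\beta\chi_n=0$.

Suppose that some $\chi_n$ is nonzero. Let $d$ be the least depth occurring in any $\chi_n$, and let $\overline\chi_n$ be the depth $d$ part of $\chi_n$. The map $\nabla_\alpha$ lowers the depth by one, while $\nabla_\beta-\nabla_\alpha$ preserves it. Hence $\nabla_\alpha\overline\chi_n=0$ for every $n\ge0$. In other words, $A_0=B_0$ for each $\overline\chi_n$. By \eqref{eq:AB}, the depth $d$ part of \eqref{eq:chi} is
\[
\sum_{n\ge0}T^n(1-e^{-TD})\pi_Y\overline\chi_n=0 .
\]
Take $n$ minimal with $\overline\chi_n\ne0$. The coefficient of $T^{n+1}$ gives $D\pi_Y\overline\chi_n=0$. By \eqref{eq:AB}, the series $A_j$ attached to $\overline\chi_n$ vanish for $j\ge1$. So no word of $\overline\chi_n$ begins with $x_0$, which contradicts Lemma~\ref{lem:Lie}(2).

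Thus all $\chi_n$ vanish, and $\psi=\psi_0\in\dmr_0$.
\end{proof}

\begin{rmk}
It follows that every element of $\addmr_0$ satisfies the adjoint reduction relations, as expected in \cite[\S1]{Anzawa2}. The counterexample of \cite{Anzawa1} equals $-[x_0,[x_1,\psi_3]]$, where $\psi_3=[x_0,[x_0,x_1]]+[[x_0,x_1],x_1]\in\dmr_0$. It is the image of $-t\otimes\psi_3$ under the map of Proposition~\ref{prop:linear}(3).
\end{rmk}

\subsection*{Conclusion}

Let $\mathcal F\colon\mathcal G\to\mathcal T$ be one of the three maps of Theorem~\ref{thm:main}. Let $d\mathcal F\colon\mathfrak g\to\mathfrak t$ be the map with the same number in Proposition~\ref{prop:linear}, tensored with $R$. It is bijective.

On the source, \emph{degree} means weight, where $t$ has weight $1$ in case (3). On the target, it means weight in case (2), and weight minus one in cases (1) and (3). Then $d\mathcal F$ preserves degrees. We need three facts.

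(a) \emph{The lowest term of the difference of two distinct elements of $\mathcal G$ lies in $\mathfrak g$. For each $\phi\in\mathcal G$ and each nonzero homogeneous $\psi\in\mathfrak g$, there is $\phi'\in\mathcal G$ such that $\phi'-\phi$ has lowest term $\psi$.}

Indeed, the lowest term of $\exp^\circledast(\psi)\circledast\phi-\phi$ is that of $\psi$. So (a) follows from Theorem~\ref{thm:Racinet}, applied over $R[[t]]$ in case (3).

(b) \emph{If $\phi,\phi'\in\mathcal G$ and $\phi'-\phi$ has lowest term $\psi$, then $\mathcal F(\phi')-\mathcal F(\phi)$ has lowest term $d\mathcal F(\psi)$.}

Indeed, $\phi'^{-1}x_1\phi'-\phi^{-1}x_1\phi$ equals $[x_1,\psi]$ up to terms of higher degree, and $d\mathcal F(\psi)\ne0$.

(c) \emph{The lowest term of the difference of two distinct elements of $\mathcal T$ lies in $\mathfrak t$.}

If two group-like series agree below some weight, their difference in that weight is primitive. This gives (c) in cases (2) and (3), where the remaining conditions are linear. In case (1), write the two elements as $\Phi=\phi^{-1}x_1\phi$ and $\Phi'=\phi'^{-1}x_1\phi'$. Multiplying on the left by elements of $\exp(Rx_1)$, we may assume that $\pair{\phi}{x_1}=\pair{\phi'}{x_1}=0$. The lowest term $\psi$ of $\phi'-\phi$ is then a Lie element outside $Rx_1$, so $[x_1,\psi]\ne0$. Both $\Phi'-\Phi$ and $E_\lambda(\Phi')-E_\lambda(\Phi)$ have lowest term $[x_1,\psi]$. Hence $[x_1,\psi]_\#$ is primitive, and $[x_1,\psi]\in R\otimes\addmr_0$.

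By (a) and (b), $\mathcal F$ is injective. To prove surjectivity, let $\Phi\in\mathcal T$, and start from any $\phi\in\mathcal G$, which exists by Theorem~\ref{thm:Racinet}. Suppose that $\Phi\ne\mathcal F(\phi)$. By (c), the lowest term of $\Phi-\mathcal F(\phi)$ is $d\mathcal F(\psi)$ for some homogeneous $\psi\in\mathfrak g$, say of degree $n$. By (a) and (b), there is $\phi'\in\mathcal G$ that agrees with $\phi$ in degrees less than $n$, and for which $\mathcal F(\phi')$ agrees with $\Phi$ in degrees at most $n$.

Repeating this step, we obtain a sequence in $\mathcal G$ that terminates or converges coefficientwise. Each defining equation of $\mathcal G$, read coefficient by coefficient, involves finitely many unknowns. So the limit lies in $\mathcal G$, and its image is $\Phi$. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{Anzawa1}
T.~Anzawa, \emph{A Lie algebra associated with adjoint multiple zeta values}, arXiv:2511.03177.

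\bibitem{Anzawa2}
T.~Anzawa, \emph{On adjoint double shuffle relations and adjoint reduction relations}, arXiv:2610.30720.

\bibitem{BR}
H.~Bachmann and Risan, \emph{Formal finite multiple zeta values}, arXiv:2608.15480.

\bibitem{EF}
B.~Enriquez and H.~Furusho, \emph{Double shuffle Lie algebra and special derivations}, arXiv:2505.02265.

\bibitem{Hirose}
M.~Hirose, \emph{Double shuffle relations for refined symmetric multiple zeta values}, Doc. Math. \textbf{25} (2020), 365--380.

\bibitem{IKZ}
K.~Ihara, M.~Kaneko and D.~Zagier, \emph{Derivation and double shuffle relations for multiple zeta values}, Compos. Math. \textbf{142} (2006), 307--338.

\bibitem{Jarossay14}
D.~Jarossay, \emph{Double m\'elange des multiz\^etas finis et multiz\^etas sym\'etris\'es}, C. R. Math. Acad. Sci. Paris \textbf{352} (2014), 767--771.

\bibitem{Jarossay}
D.~Jarossay, \emph{Adjoint cyclotomic multiple zeta values and cyclotomic multiple harmonic values}, arXiv:1412.5099.

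\bibitem{KZ}
M.~Kaneko and D.~Zagier, \emph{Finite multiple zeta values}. See also M.~Kaneko, \emph{An introduction to classical and finite multiple zeta values}, Publ. Math. Besan\c{c}on 2019/1, 103--129.

\bibitem{Racinet}
G.~Racinet, \emph{Doubles m\'elanges des polylogarithmes multiples aux racines de l'unit\'e}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 185--231.

\bibitem{Ren}
M.~Ren, \emph{Double shuffle relations and double antipodes}, arXiv:2607.28163.

\bibitem{Reutenauer}
C.~Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.

\bibitem{Schneps}
L.~Schneps, \emph{Double shuffle and Kashiwara--Vergne Lie algebras}, J. Algebra \textbf{367} (2012), 54--74.

\bibitem{Yasuda}
S.~Yasuda, \emph{Finite real multiple zeta values generate the whole space $Z$}, Int. J. Number Theory \textbf{12} (2016), 787--812.

\end{thebibliography}

\end{document}
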